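\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sN}{\mathsf N}
\newcommand{\bp}{\mathbf p}
\newcommand{\vt}{\vartheta}
\newcommand{\hv}{\widehat\vartheta}
\newcommand{\trs}{\mathrm{Tr_s}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rk}{\operatorname{rk}}

\title{A Riemann-Roch formula for the asymptotic torsion forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
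We compute, modulo exact forms, the whole asymptotic expansion of the analytic torsion forms of the flat bundles $F_p$ of Bismut-Ma-Zhang, whose existence was proved by Q.~Ma. Under the same nondegeneracy condition, and once the metric anomaly is removed, the torsion is a polynomial in $p$ up to an exponentially small error. This polynomial is given by a Riemann-Roch formula involving Bott's secondary classes. For large $p$, the $L^2$-torsion is exactly equal to it.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Backgrounds}
Ray-Singer \cite{RS} defined the analytic torsion of a flat vector bundle from the determinants of its Hodge Laplacians. For a fibration, Bismut-Lott \cite{BL} extended it to an even differential form on the base.

M\"uller \cite{Mu} found that on a closed hyperbolic $3$-manifold the torsion of $\mathrm{Sym}^p\mathbb C^2$ grows like $p^2$ times the volume. Bismut-Ma-Zhang \cite{BMZ} put this in a general framework. They obtained flat bundles $F_p$ on any compact manifold by quantizing the powers of a positive line bundle, and computed the leading term of the torsion forms under a nondegeneracy condition. Q.~Ma \cite[Theorem 0.1]{Ma} then proved that there is an asymptotic expansion to all orders, with locally computable coefficients $W_i$. He also computed $W_1$ for a reductive structure group, invariant metrics and a twisting bundle of rank one \cite[Theorem 0.3]{Ma}.

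To our knowledge, the higher coefficients have been determined only on locally symmetric spaces. There, harmonic analysis shows that the $L^2$-torsion is a polynomial in $p$; see Bergeron-Venkatesh \cite{BV}, M\"uller-Pfaff \cite{MP} and Liu \cite{Liu}. For the analogous expansion of the holomorphic torsion, see Finski \cite{Fi} and K\"ohler \cite{Ko}.

We show that the polynomial behavior holds without any symmetry, and we compute the polynomial in every degree.

\subsection{A closed formula for the full expansion}
Let $\pi\colon M\to S$ be a fibration of closed connected manifolds, with fibre $X$ of dimension $m$, horizontal bundle $T^HM$ and metric $g^{TX}$. Let $e(TX)$ be the Euler form of the associated connection $\nabla^{TX}$. For a flat Hermitian bundle $F$ on $M$, put $\omega^F=(g^F)^{-1}\nabla^Fg^F$ and
\[
h(F)=\sqrt{2\pi i}\,\varphi\,\mathrm{Tr}\big[h(\omega^F/2)\big],\qquad h(x)=xe^{x^2},
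\]
where $\varphi$ multiplies $k$-forms by $(2\pi i)^{-k/2}$. Let $\cT(F)$ be the Bismut-Lott torsion form, normalized as in \cite{BL,Ma}. If $F$ is acyclic along $X$, then $d\cT(F)=\int_Xe(TX)h(F)$. We write $\alpha^{[k]}$ for the part of degree $k$ of a form, and fibre integration commutes with $d$.

Let $N$ be a compact connected complex manifold of dimension $n$, with a holomorphic line bundle $L$ and a holomorphic vector bundle $\xi$. We assume that $\Gamma=\pi_1(M)$ acts holomorphically on $(N,L,\xi)$. This includes the setting of \cite{BMZ,Ma}, where $\Gamma$ acts through the holonomy of a flat $G$-bundle; the auxiliary flat bundle of \cite{Ma} can be absorbed in $\xi$. Let $q\colon\cN\to M$ be the associated flat fibration with fibre $N$. An equivariant holomorphic bundle $\eta$ on $N$ defines a bundle $\eta$ on $\cN$, and a flat bundle $F(\eta)$ on $M$ with fibre $H^0(N,\eta)$. Set
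\[
F_p=F(L^p\otimes\xi).
\]

Let $g^L$ be a metric on $L$ over $\cN$ that is positive along $N$. Let $d^M$ be the derivative along the flat horizontal distribution of $\cN$, and put $\vt^L=-\frac12(g^L)^{-1}d^Mg^L$. We assume the \emph{nondegeneracy condition} of \cite{BMZ}:
\begin{equation}\label{nd}
\vt^L|_{TX}\ \text{ vanishes nowhere on }\cN.
\end{equation}
Then $F_p$ is acyclic along $X$ for large $p$. Two kinds of forms on $\cN$ enter our formula.

The first is the Mathai-Quillen angular form $\Psi^L\in\Omega^{m-1}(\cN,o(TX))$ of the section \eqref{nd}. For even $m$, it is normalized by $d\Psi^L=q^*e(TX)$. For odd $m$, it is half the Euler form of $\ker(\vt^L|_{TX})$, oriented so that $\vt^L$ followed by this orientation orients $TX$.

Since $\int_Nc_1(L)^n\neq0$, the map $q^*$ is injective in cohomology, so $e(TX)$ is exact. Fix $\beta$ with $d\beta=e(TX)$; for odd $m$ one may take $\beta=0$. For acyclic $F$, set
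\begin{equation}\label{tau}
\tau(F)=\Big[\cT(F)-\int_X\beta\wedge h(F)\Big]\in H^{\mathrm{even}}(S,\mathbb R).
\end{equation}
This class is independent of $g^F$, and it determines $\cT(F)$ modulo exact forms.

The second comes from Bott's vanishing theorem \cite{Bo}. Let $Q$ be a real homogeneous polynomial of degree $k+1>n$ in the Chern classes of equivariant bundles, where $c_i$ has degree $i$. Its Chern-Weil form on $\cN$ vanishes for Bott connections, and transgression gives a closed real form $\widetilde Q$ of degree $2k+1$ (see \S\,\ref{bott}).

Let $[\,\cdot\,]_k$ denote the part of degree $k$ of a characteristic class. Put $\kappa_j=(2j+1)!/(4^jj!^2)$ and
\begin{equation}\label{P}
P_j(p)=\kappa_j\int_{\cN/S}(\Psi^L-q^*\beta)\wedge
\Big(\big[\Td(TN)\,\ch(L^p\otimes\xi)\big]_{n+j+1}\Big)^{\!\sim}\ \in H^{2j}(S,\mathbb R).
\end{equation}
This is a polynomial in $p$ of degree at most $n+j+1$. Our main result is the following.

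\begin{theo}\label{A}
Assume \eqref{nd}. There is $c>0$ such that for every $j\geq0$, as $p\to+\infty$,
\[
\tau^{[2j]}(F_p)=P_j(p)+O(e^{-cp}).
\]
\end{theo}

The coefficients of \cite{Ma} are defined by $\cT^{[2j]}(F_p)\sim\sum_ip^{n+j+1-i}(\int_XW_i)^{[2j]}$. Expanding \eqref{P} in $p$, we get all of them.

\begin{coro}
Let $m$ be odd. The class of $(\int_XW_i)^{[2j]}$ is zero for $i>n+j+1$. For $i\leq n+j+1$ it equals
\[
\kappa_j\int_{\cN/S}\Psi^L\wedge\Big(\frac{c_1(L)^{n+j+1-i}}{(n+j+1-i)!}\,\big[\Td(TN)\ch(\xi)\big]_i\Big)^{\!\sim}.
\]
\end{coro}

Unlike the expansion of \cite{Ma}, these statements are made in cohomology. Nothing is lost in degree $0$, that is, for the Ray-Singer torsion.

\subsection{The $L^2$-torsion}
Let $\cT_{L^2}$ be the torsion form defined with the $\Gamma$-trace on the universal cover of $M$ (see \cite[\S\,5.2]{Ma}), and define $\tau_{L^2}$ as in \eqref{tau}. For it, the error term disappears.

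\begin{theo}\label{B}
Assume \eqref{nd}. For all sufficiently large $p$ and all $j\geq0$,
\[
\tau^{[2j]}_{L^2}(F_p)=P_j(p).
\]
\end{theo}

For example, let $S$ be a point, let $m$ be odd, and let $\Gamma$ act on $(\mathbb P^1,\mathcal O(1))$ through $\mathrm{SL}_2(\mathbb C)$. Then $TN=L^2$, and the part of degree $2$ of $2xe^{px}/(1-e^{-2x})$ is $\frac{x^2}2(p^2+2p+\frac23)$. So whenever \eqref{nd} holds, there is a constant $w$ such that for large $p$
\[
\cT_{L^2}(\mathrm{Sym}^p\mathbb C^2)=w\big(p^2+2p+\tfrac23\big).
\]
On a hyperbolic $3$-manifold this agrees with the formula of \cite{BV} quoted in \cite[\S\,6.7]{Ma}.

\begin{remark}
Theorem \ref{A} is sharp in two respects. Take $X=\mathbb S^1$, let $N$ and $S$ be points, and let $L$ have holonomy $e^a$. Then $\cT(F_p)=-\log|2\sinh(pa/2)|$. For $a>0$ the remainder is equivalent to $e^{-pa}$, so it is no better than exponential. For imaginary $a$, condition \eqref{nd} fails, and for a suitable Liouville number $a/2\pi i$ the torsion is not even polynomially bounded.
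\end{remark}

\subsection{Main techniques}
We do not compute higher heat coefficients. We show that the torsion satisfies enough identities to be determined by its leading term.

\subsubsection{Nilpotence}
Finite propagation speed \cite{CGT} makes the torsion local up to $O(e^{-cp})$. The covering argument which shows that reduced $K$-theory is nilpotent then shows that long products of virtual flat bundles of rank zero do not contribute. With the Koszul complex, this gives a difference equation in $p$.

\subsubsection{An Adams relation}
We compute in two ways the torsion of $F_p\boxtimes F_p$ on $X\times X$, equivariant under the exchange of factors. This adapts Nori's tensor power proof of the Riemann-Roch theorem \cite{No}. The resulting identity forces the Todd class to appear.

\subsubsection{The leading term}
We rewrite the leading term of \cite{BMZ} with Bott forms and apply it on a flag bundle. When $N$ is a point, the result has the shape of the local term in the Bismut-Zhang theorem \cite{BZ}. A Riemann-Roch formula for the odd classes of $F_p$ themselves is due to Y.~Zhang \cite{Zh}. The constants $\kappa_j$ are those of the Chern normalization of \cite{BG}.

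\subsection{The organization of the paper}
In \S\,1 we localize equivariant torsion forms. In \S\,2 we prove that the torsion is asymptotically polynomial, and in \S\,3 we establish the Adams relation. Theorem \ref{A} is proved in \S\,4 and Theorem \ref{B} in \S\,5. The letters $C,c$ denote positive constants that may change from line to line.

\section{Equivariant torsion forms and their localization}

This section contains the analysis used later. In \S\,\ref{forms} we introduce torsion forms for complexes of flat bundles with an involution. In \S\,\ref{loc} we show that a large spectral gap makes them local.

\subsection{Torsion forms of flat complexes}\label{forms}
Let $Z\to S$ be a fibration with closed fibres, a horizontal bundle and a fibrewise metric. Let $\sigma$ be an involution of $Z$ over $S$ preserving these data. We always assume that the fixed point set $Z^\sigma$ is a union of copies of $M$, on which the data induce $T^HM$ and a constant multiple of $g^{TX}$. This includes the case $Z=M$, $\sigma=1$.

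A \emph{flat complex} is a bounded complex $(\cE,v)$ of $\sigma$-equivariant flat bundles on $Z$, with $v$ parallel, equipped with invariant metrics. Then $A'=d+v$ is a flat superconnection on the fibrewise forms with values in $\cE$. Let $\sN$ be the total degree operator and $\sN_\cE$ the degree operator of $\cE$. Let $\cD_u$ be the sum of the fibrewise operator $d+uv$ and its adjoint.

Pull everything back to $S\times(0,\infty)^2$, with coordinates $(t,u)$, and multiply the $L^2$-metric by $t^{\sN}u^{2\sN_\cE}$. Let $A''$ be the adjoint of $A'$. Then $B=(A''-A')/2$ is conjugate to
\[
B_{t,u}+\sN\frac{dt}{2t}+\sN_\cE\frac{du}u,
\]
where $B_{t,u}$ is the rescaled Bismut-Lott operator of $d+uv$. It is smooth up to $u=0$, and $B_{t,u}^2+t\cD_u^2/4$ has positive degree in $\Lambda(T^*S)$. Since $B$ supercommutes with $(A'+A'')/2$, the form
\[
\mathbf h=\sqrt{2\pi i}\,\varphi\,\trs[\sigma h(B)]=h_{t,u}+\frac{dt}t\wedge h^\wedge_{t,u}+\frac{du}u\wedge h^\vee
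\]
is closed. Here only $h^\vee$ may contain $dt$.

We use the following results for a single flat bundle $\cE$, from \cite[\S\,3]{BL} and \cite[Chapter 3]{BG}. For $\lambda>0$, the form $\trs[\sigma e^{\lambda B^2}]$ is the Lefschetz number of $\sigma$. Since $e(TX)$ is exact, we have $\chi(X)=0$, so that
\begin{equation}\label{lef}
\trs[\sigma e^{\lambda B^2}]=0.
\end{equation}
Let $h_\sigma(\cE)$ be defined like $h(\cE)$, with $\sigma$ inserted in the trace. As $t\to0$,
\begin{equation}\label{small}
h_{t,0}=\int_{Z^\sigma/S}e(TX)\,h_\sigma(\cE)+O(\sqrt t),\qquad h^\wedge_{t,0}=O(\sqrt t).
\end{equation}

For a complex, put $h_\sigma(\cE)=\sum(-1)^ih_\sigma(\cE^i)$. By \eqref{lef}, applied to each $\cE^i$, the estimates \eqref{small} still hold, and $h^\vee$ vanishes at $u=0$. Thus $\mathbf h$ extends smoothly to $u=0$. Let $\gamma$ be the broken line from $(0,0)$ to $(t,0)$ to $(t,u)$, and set
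\begin{equation}\label{Theta}
\Theta_{t,u}=-\int_\gamma\mathbf h-\int_{Z^\sigma/S}\beta\wedge h_\sigma(\cE).
\qquad\text{Then}\quad d\Theta_{t,u}=-h_{t,u}.
\end{equation}

We call the complex \emph{acyclic} if $\cD_1$ is invertible. In this case $\mathbf h$ decays exponentially as $t\to\infty$, locally uniformly in $u>0$, and we define
\[
\tau_\sigma(\cE,v)=\Big[\Theta_{t,u}-\int_t^\infty h^\wedge_{t',u}\frac{dt'}{t'}\Big]\in H^{\mathrm{even}}(S).
\]
By Stokes' formula this is independent of $t,u>0$. For a flat bundle on $Z=M$ it is the class \eqref{tau}.

We will also use that, for a graded tensor product,
\begin{equation}\label{prod}
\trs[\sigma h(B_1+B_2)]=\trs[\sigma h(B_1)]\trs[\sigma e^{B_2^2}]+\trs[\sigma e^{B_1^2}]\trs[\sigma h(B_2)].
\end{equation}

\begin{lemma}\label{add}
The class $\tau_\sigma$ is independent of the metric on $\cE$, and it is additive in short exact sequences of acyclic complexes. If the cohomology bundles $\mathcal H^i$ of $(\cE,v)$ are acyclic, then $\tau_\sigma(\cE,v)=\sum(-1)^i\tau_\sigma(\mathcal H^i)$.
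\end{lemma}
\begin{proof}
A path of metrics gives a closed form on $S\times[0,1]$, which proves the first claim.

Given an exact sequence, split it smoothly and equivariantly, and multiply the off-diagonal part of $A'$ by $s\in[0,1]$. For $s>0$ we get a complex isomorphic to the middle term, and for $s=0$ the direct sum. All these complexes are acyclic, so the integrals defining $\tau_\sigma$ converge uniformly in $s$. Additivity follows by continuity.

Finally, $\cE$ is filtered by subcomplexes whose quotients are the shifted $\mathcal H^i$ and complexes $E\xrightarrow{1}E$. For the latter, $\mathbf h=0$ by \eqref{prod} and \eqref{lef}, because $\mathbb C\xrightarrow1\mathbb C$ has Euler characteristic zero.
\end{proof}

On the sphere $\mathbb S^l\subset\mathbb R\times\mathbb R^l$ we use the involution $(a,w)\mapsto(a,-w)$, whose Lefschetz number is $2$. On $M\times_SM$ we use the exchange of factors.

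\begin{lemma}\label{kun}
Let $F$ be an acyclic flat bundle on $M$. On $M\times\mathbb S^l$ we have $\tau_\sigma(F)=2\tau(F)$. On $(M\times_SM)\times\mathbb S^l$ we have $\tau_\sigma^{[2j]}(F\boxtimes F)=2^{j+2}\tau^{[2j]}(F)$.
\end{lemma}
\begin{proof}
By \eqref{prod} and \eqref{lef}, the sphere contributes a factor $2$. On $M\times_SM$, the involution acts as the graded exchange on $\Omega(X,F)\widehat\otimes\,\Omega(X,F)$. Hence
\[
\trs[\sigma h(B\,\widehat\otimes\,1+1\,\widehat\otimes\,B)]=2\trs[Be^{2B^2}]=\sqrt2\,\trs[h(\sqrt2B)].
\]
The operator $\sqrt2B$ is obtained from $B$ by replacing $t$ with $2t$ and multiplying $k$-forms on $S\times(0,\infty)$ by $2^{k/2}$. So the part of degree $2j+1$ gets a factor $2^{j+1}$. The same computation gives $h_\sigma^{[2j+1]}(F\otimes F)=2^{j+1}h^{[2j+1]}(F)$.
\end{proof}

\subsection{Localization}\label{loc}
Consider a family of flat complexes depending on a large parameter $p$. We call it \emph{tame} if the rank of $\cE$, and the norm of each covariant derivative of $\omega^\cE$ and of $v$, are bounded by powers of $p$. Derivatives are taken with the unitary connection $\nabla^{\mathrm u}=\nabla^\cE+\omega^\cE/2$. We say that $\cD_u$ has a \emph{gap} on $U\subset Z$ if $\cD_u^2\geq cp^2$ on sections supported in $U$.

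The forms $h_{t,u}$, $h^\wedge_{t,u}$, $h^\vee$ are fibre integrals of densities, obtained by evaluating a kernel at $(\sigma x,x)$. Let $k_t(x)$ be any of them.

\begin{lemma}\label{heat}
Consider a tame family, $0\leq u\leq p$ and $\varepsilon>0$. Distances and balls are taken in the fibres.
\begin{enumerate}
\item[(a)] If $t\leq1$ and $d(x,\sigma x)\geq\varepsilon$, then $|k_t(x)|\leq C(p/t)^Ce^{-c/t}$.
\item[(b)] For $t\leq1$, the same bound holds for the difference of the densities of two tame families that are isomorphic near the $\varepsilon$-balls around $x$ and $\sigma x$.
\item[(c)] If $\cD_u$ has a gap on the $\varepsilon$-ball around $x$, then $|k_t(x)|\leq Ce^{-cp}$ for $1/2\leq pt\leq2$.
\item[(d)] If $\cD_u$ has a gap on $Z$, then $|k_t(x)|\leq Ce^{-cp^2t}$ for $pt\geq1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\cD=\cD_u$. By Duhamel's formula, the kernel is a finite sum of integrals over simplices of operators
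\begin{equation}\label{duh}
t^bQ_0e^{-t_0\cD^2}Q_1\cdots Q_ae^{-t_a\cD^2},\qquad t_0+\dots+t_a=t/4.
\end{equation}
Here $a$ and $|b|$ are bounded, and the $Q_i$ are fibrewise differential operators whose coefficients, with all derivatives, are polynomially bounded in $p$. By the Lichnerowicz formula, the Sobolev norm of order $k$ is equivalent to $\|(1+\cD^2)^{k/2}\cdot\|$ up to a power of $p$. By Kato's inequality, the Sobolev embedding constants do not depend on $\cE$.

Each heat operator in \eqref{duh} is thus polynomially bounded on each Sobolev space. One of the $t_i$ is at least $t/(4a+4)$, and for $t\leq1$ the corresponding factor gains any number of derivatives at the cost of a power of $p/t$. So the kernel and its derivatives are bounded by powers of $p/t$. Applying the spectral theorem to this factor gives (d).

Fix $r$ much smaller than $\varepsilon$. Cutting off the Fourier integral of the Gaussian, write $e^{-s\lambda^2}=f_s(\lambda)+g_s(\lambda)$, where $f_s$ is even and $\widehat f_s$ is supported in $[-r,r]$. For $s\leq1$,
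\[
|\lambda^kf_s(\lambda)|\leq C_ks^{-k/2},\qquad|\lambda^kg_s(\lambda)|\leq C_ke^{-c/s}.
\]
Replacing each heat operator in \eqref{duh} with $f_{t_i}(\cD)$ therefore changes the kernel by at most $C(p/t)^Ce^{-c/t}$. By finite propagation speed, the new product moves supports by at most $(a+1)r<\varepsilon$, and it depends only on the data within that distance. This proves (a) and (b).

In (c), finite propagation speed also lets us compute $f_{t_i}(\cD)$ near $x$ with the Dirichlet realization of $\cD^2$ on the ball. For the largest $t_i$, its $L^2$-norm is then at most $e^{-ct_ip^2}+Ce^{-c/t_i}=O(e^{-cp})$. Interpolation with the polynomial bounds gives an exponentially small bound between any two Sobolev spaces, which proves (c).
\end{proof}

We write $\alpha\equiv\alpha'$ if $\alpha-\alpha'$ is the sum of an exact form and a form that is uniformly $O(e^{-cp})$. Put
\[
\Theta(\cE)=\Theta_{1/p,0},\qquad\Theta(\cE,v)=\Theta_{1/p,p}.
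\]
Below, ``near $Z^\sigma$'' means on a neighborhood that does not depend on $p$.

\begin{prop}\label{trunc}
For tame families, the following hold modulo $\equiv$.
\begin{enumerate}
\item[(i)] $\Theta(\cE)$ depends only on the data near $Z^\sigma$.
\item[(ii)] Consider a tame homotopy of metrics and horizontal bundles. If $\cD_0$ keeps a gap near $Z^\sigma$, then $\Theta(\cE)$ is constant. If $\cD_p$ does, then $\Theta(\cE,v)$ is constant.
\item[(iii)] If $\cD_u$ has a gap near $Z^\sigma$, uniformly for $0\leq u\leq p$, then $\Theta(\cE,v)\equiv\Theta(\cE)$.
\item[(iv)] If $\cD_0$ has a gap on $Z$, then $\Theta(\cE)\equiv\tau_\sigma(\cE,0)$. If $\cD_p$ has a gap on $Z$, then $\Theta(\cE,v)\equiv\tau_\sigma(\cE,v)$.
\end{enumerate}
\end{prop}
\begin{proof}
Statement (i) follows by integrating Lemma \ref{heat}(a),(b) over $0<t\leq1/p$, and (iv) follows from Lemma \ref{heat}(d).

For (ii), apply \eqref{Theta} over $S\times[0,1]$. By Lemma \ref{heat}(a),(c), the form $d\Theta$ is exponentially small there. Now integrate over $[0,1]$.

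For (iii), the form $h^\vee$ at $t=1/p$ is $O(e^{-cp})$ by Lemma \ref{heat}(a),(c). It vanishes at $u=0$, and its $u$-derivative is polynomially bounded. Splitting the integral at $u=e^{-cp}$ shows that $\int_0^ph^\vee du/u$ is exponentially small.
\end{proof}

\begin{prop}\label{nil}
Let $Z$ be $M$ or $M\times\mathbb S^l$, and let $E_1,\dots,E_\nu$ be flat bundles on $M$, with $\nu>\dim M$. Let $\cE$ be a tame family of flat bundles on $Z$ whose tensor product with any fixed flat Hermitian bundle from $M$ has a gap near $Z^\sigma$. Then
\[
\Theta\Big(\cE\otimes\prod_{i=1}^\nu(E_i-\rk E_i)\Big)\equiv0.
\]
\end{prop}
\begin{proof}
Cover $M$ by open sets $U_1,\dots,U_\nu$, each a disjoint union of contractible sets. One can group the open stars of a barycentric subdivision by dimension. After shrinking the cover, we may give $E_i$ a metric that is parallel on $U_i$. By Proposition \ref{trunc}(ii), this choice is harmless.

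Expand the product as an alternating sum of bundles $E_J$, $J\subset\{1,\dots,\nu\}$, where the $i$-th factor of $E_J$ is $E_i$ if $i\in J$ and $\mathbb C^{\rk E_i}$ otherwise. Over $U_i$, the terms $J$ and $J\cup\{i\}$ are isomorphic as flat Hermitian bundles. So the terms containing $\beta$ cancel pointwise. The heat densities cancel up to $C(p/t)^Ce^{-c/t}$ by Lemma \ref{heat}(b), with $\varepsilon$ small compared to a Lebesgue number of the cover. Integrating over $0<t\leq1/p$ completes the proof.
\end{proof}

\section{Toeplitz operators and the polynomial behavior}

In \S\,\ref{gaps} we prove a spectral gap that is uniform over a cone of line bundles. In \S\,\ref{poly} we deduce that the torsion is asymptotically polynomial, and in \S\,\ref{flag} we pass to a flag bundle.

\subsection{Spectral gap}\label{gaps}
\begin{defi}
Hermitian equivariant line bundles $L_0,\dots,L_k$, $k\geq1$, form a \emph{positive system} if $L_1,\dots,L_k$ are positive along $N$, and $L_0$ with its metric is the pull-back of such a bundle by an equivariant holomorphic map. The system is \emph{nondegenerate} if no convex combination of the $\vt^{L_i}|_{TX}$ has a zero.
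\end{defi}

For $\bp\in\mathbb Z^{k+1}$, put $L_\bp=\bigotimes L_i^{p_i}$, $\vt_\bp=\sum p_i\vt^{L_i}$ and $p=\sum p_i$. We call $\bp$ \emph{large} if all $p_i\geq0$ and $p_1+\dots+p_k$ is large. A single bundle $L$ is the case $L_0=L_1=L$.

Fix an equivariant Hermitian bundle $\eta$ and a volume form along $N$, and give $F(L_\bp\otimes\eta)$ the $L^2$-metric. Let $\Pi$ be the Bergman projection and $T_g=\Pi g\Pi$. The next lemma holds over any fibration $Z\to S$ in place of $M\to S$. We write $|\vt|$ for the norm of the restriction of $\vt$ to the fibres of this fibration.

\begin{lemma}\label{gap}
For a positive system and large $\bp$, the higher cohomology of $L_\bp\otimes\eta$ vanishes, the family $F(L_\bp\otimes\eta)$ is tame, and
\[
\cD_0^2\geq T_{|\vt_\bp|^2}-Cp.
\]
If $L_\bp=L^p$, if $(\eta,\phi)$ is a complex of equivariant bundles and $v=T_\phi$, then for $0\leq u\leq p$,
\[
\cD_u^2\geq T_{p^2|\vt^L|^2+u^2[\phi,\phi^*]}-Cp.
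\]
\end{lemma}
\begin{proof}
For large $\bp$, the curvature of $L_\bp\otimes\eta\otimes K_N^{-1}$ is bounded below, in the sense of Nakano, by the K\"ahler form $\Omega=\pi c_1(L_\bp)$. The $L^2$-estimate for $\bar\partial$ \cite{De} gives the vanishing, and also
\begin{equation}\label{hor}
\|(1-\Pi)g\Pi\|\leq\sup|\bar\partial g|_\Omega.
\end{equation}

Differentiate $\langle T_gs,s'\rangle$ for local flat sections $s,s'$. We get
\begin{equation}\label{der}
\omega=T_f,\qquad\nabla T_g=T_{\nabla g}+T_{fg}-T_fT_g,
\end{equation}
where $f=-2\vt_\bp+f_0$ and $f_0$ is independent of $\bp$. Iterating \eqref{der} proves tameness, the rank being polynomial by Riemann-Roch.

Since $L_0$ is a pull-back, $|\bar\partial(p_0\vt^{L_0})|_\Omega\leq C\sqrt{p_0}$. The other terms of $\bar\partial f$ are $O(\sqrt{p_1+\dots+p_k})$. So $\|(1-\Pi)f\Pi\|\leq C\sqrt p$. Now $T_{fg}-T_fT_g=\Pi f(1-\Pi)g\Pi$. For a fibrewise orthonormal frame $e_i$, it follows that
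\[
\|\omega^2\|+\|\nabla^{\mathrm u}\omega\|\leq Cp,\qquad\tfrac14\sum\omega(e_i)^2=T_{|\vt_\bp|^2}+O(p).
\]
The Lichnerowicz formula \cite[Theorem 3.11]{BL} gives
\[
\cD_0^2\geq\tfrac14\sum\omega(e_i)^2-C(1+\|\omega^2\|+\|\nabla^{\mathrm u}\omega\|),
\]
and the first inequality follows.

For the second, \eqref{hor} gives $\|(1-\Pi)\phi^*\Pi\|=O(p^{-1/2})$. Hence $[v,v^*]=T_{[\phi,\phi^*]}+O(1/p)$ and $[\omega,v]=O(1)$. Finally, $\cD_u^2-\cD_0^2-u^2[v,v^*]$ is an endomorphism of norm at most $Cu\|[\omega,v]\|$.
\end{proof}

\subsection{The limit functional}\label{poly}
Let $K$ be the Grothendieck ring of equivariant holomorphic vector bundles on $N$, tensored with $\mathbb Q$. Let $I$ be the ideal generated by the classes $E-\rk E$, where $E$ is a finite-dimensional representation of $\Gamma$. Fix any $\nu>\dim M$, and put $\overline K=K/I^\nu$.

\begin{lemma}\label{uni}
Every equivariant line bundle $\lambda$ is unipotent in $\overline K$.
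\end{lemma}
\begin{proof}
Suppose that $\lambda$ is generated by $W=H^0(N,\lambda)$. The Koszul complex gives $\sum(-1)^i\Lambda^iW\cdot\lambda^{-i}=0$, so $(1-\lambda^{-1})^{\dim W}\in I$. In general, $\lambda$ is the quotient of $\lambda\otimes L^a$ by $L^a$, and both are globally generated for large $a$.
\end{proof}

\begin{prop}\label{lim}
For a nondegenerate positive system, there is a unique linear map $\tau_\infty\colon\overline K\to H^{\mathrm{even}}(S,\mathbb R)$ such that, for each $\eta$ and all large $\bp$,
\[
\tau\big(F(L_\bp\otimes\eta)\big)=\tau_\infty(L_\bp\eta)+O(e^{-cp}).
\]
The first term on the right is a polynomial in $\bp\in\mathbb Z^{k+1}$.
\end{prop}
\begin{proof}
Put $f_\eta(\bp)=\tau(F(L_\bp\otimes\eta))$. By Lemmas \ref{gap} and \ref{add}, it is defined for large $\bp$ and additive in $\eta$, so it extends to $\eta\in K$. By Propositions \ref{trunc}(iv) and \ref{nil}, it is $O(e^{-cp})$ for $\eta\in I^\nu$. Multiplying $\eta$ by $L_i-1$ applies the difference operator $\Delta_i$ in the variable $p_i$. By Lemma \ref{uni}, all differences of $f_\eta$ of sufficiently high order are therefore $O(e^{-cp})$.

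Suppose that a function $f$ satisfies $\Delta_if=Q_i+O(e^{-cp})$ with polynomials $Q_i$. Then $\Delta_iQ_l=\Delta_lQ_i$, so after subtracting a polynomial from $f$ we may assume that all $Q_i$ vanish. Summing along increasing lattice paths then shows that $f$ converges exponentially fast to a constant.

By descending induction on the order of the differences, $f_\eta=Q_\eta+O(e^{-cp})$ for a unique polynomial $Q_\eta$. Put $\tau_\infty(\eta)=Q_\eta(0)$. Since $Q_{L_i\eta}$ is the translate of $Q_\eta$ in the variable $p_i$, we get $Q_\eta(\bp)=\tau_\infty(L_\bp\eta)$. Uniqueness follows from Lemma \ref{uni}.
\end{proof}

By uniqueness, $\tau_\infty$ does not change if we replace the system with a single bundle $L_\bp$, where all $p_i\geq0$ and $p_1+\dots+p_k>0$.

\subsection{The flag bundle}\label{flag}
Let $\rho\colon N'\to N$ be the fibre product of the complete flag bundles of $\xi$ and $TN$. Then $\rho^*\xi$ and $TN'$ have equivariant filtrations whose quotients belong to the lattice of tautological line bundles. Choose a basis $\lambda_1,\dots,\lambda_k$ of this lattice consisting of relatively ample bundles, with the metrics induced by metrics on $\xi$ and $TN$. For large $a$, the bundles
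\begin{equation}\label{sys}
L_0=\rho^*L,\qquad L_i=L_0^a\otimes\lambda_i
\end{equation}
form a nondegenerate positive system on $N'$. Let $\tau'_\infty$ be its functional.

\begin{lemma}\label{push}
We have $\tau'_\infty(\rho^*\eta)=\tau_\infty(\eta)$.
\end{lemma}
\begin{proof}
Since $L$ is ample and $N$ is smooth, equivariant coherent sheaves on $N$ have finite equivariant locally free resolutions. So the direct image $\rho_!$ is defined on $K$. It commutes with multiplication by representations of $\Gamma$, hence descends to $\overline K$.

Fix a large $b$. We have $F(L_0^pL_1^b\rho^*\eta)=F(L^p\eta\,\rho_*L_1^b)$. Letting $p\to\infty$ in Proposition \ref{lim} on $N'$ and on $N$, we get two equal polynomials in $p$. Their values at $p=0$ give
\[
\tau'_\infty(L_1^b\rho^*\eta)=\tau_\infty(\eta\,\rho_!L_1^b).
\]
By Lemma \ref{uni}, both sides are polynomials in $b\in\mathbb Z$. Take $b=0$.
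\end{proof}

\section{The Adams relation}

This section is devoted to the following identity. After a reduction in \S\,\ref{stab}, we compute one equivariant torsion in two ways in \S\,\ref{doub} and \S\,\ref{kos}, and we compare the results in \S\,\ref{concl}.

\begin{theo}\label{adams}
Assume \eqref{nd}, and suppose that $TN$ has an equivariant filtration with line bundle quotients $\alpha_1,\dots,\alpha_n$. For every equivariant line bundle $\eta$,
\[
\tau_\infty^{[2j]}\Big(\eta^2\prod_{b=1}^n(1+\alpha_b^{-1})^{-1}\Big)=2^{j+1}\tau_\infty^{[2j]}(\eta).
\]
\end{theo}

The inverses exist in $\overline K$ by Lemma \ref{uni}. Replacing $L$ with a power, we assume that $L$ is very ample.

\subsection{Reduction to a stably trivial tangent bundle}\label{stab}
Choose a Euclidean bundle $\mathcal V$ on $M$, of positive even rank, such that $TX\oplus\mathcal V$ is trivial. Let $M'\to M$ be the unit sphere bundle of $\mathcal V\oplus\mathbb R$, with fibre $Y$. The fibres $X'$ of $M'\to S$ have a tangent bundle that is stably trivial over $M'$. Condition \eqref{nd} pulls back to $M'$.

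Let $F$ be a flat bundle on $M$ such that $H^\bullet(Y,F)=F\oplus(F\otimes o(\mathcal V))$ is acyclic along $X$. The functoriality theorem of X.~Ma \cite[Theorem 0.1]{XMa} states that, modulo exact forms,
\[
\cT_{M'/S}(F)=\cT_{M/S}\big(H^\bullet(Y,F)\big)+\int_Xe(TX)\,\cT_{M'/M}(F)+\int_{X'}\widetilde e\wedge h(F).
\]
Here $\widetilde e$ is the Chern-Simons form with $d\widetilde e=e(TX')-e(TX)e(TY)$.

The form $\cT_{M'/M}(F)$ is closed, its differential being $2h(F)-2h(F)$. Since $e(TX)$ is exact, the middle term is exact. With the primitive $\beta'=\beta\wedge e(TY)+\widetilde e$ of $e(TX')$, we obtain
\[
\tau_{M'}(F)=\tau(F)+\tau(F\otimes o(\mathcal V)).
\]
The two bundles on the right are locally isomorphic. By Lemma \ref{heat}(b),(d), the functional $\tau_\infty$ of $M'$ is thus twice that of $M$.

It therefore suffices to prove Theorem \ref{adams} when $TX\oplus\mathbb R^l$ is trivial for some $l\geq1$. We assume this from now on.

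\subsection{Doubling the fibre}\label{doub}
Consider
\[
Z'=(M\times_SM)\times\mathbb S^l,\qquad Z=M\times\mathbb S^{m+l},
\]
and let $x\colon Z\to M$ be the projection. In both cases the fixed point set consists of two copies of $M$, with trivial normal bundle of rank $m+l$. We identify tubular neighborhoods of these sets, equivariantly and over $S$. The two projections of $Z'$ to $M$ then define maps $x_1,x_2$ near $Z^\sigma$.

Composing with radial contractions of the normal discs and a cut-off, we get smooth maps $x_1^s,x_2^s\colon Z\to M$ over $S$, for $s\in[0,1]$. They are exchanged by $\sigma$ and equal $x$ on $Z^\sigma$. Moreover $x_i^0=x$, and $x_i^1=x_i$ near $Z^\sigma$. We also choose invariant metrics and horizontal bundles on $Z$, affine in $s$. For $s=0$ we take the product data with the metric $2g^{TX}$ on $TX$. For $s=1$ we take data which near $Z^\sigma$ are those of $Z'$.

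Parallel transport in $s$ identifies $x_i^{s*}\cN$ with $x^*\cN$. Pulling back the metrics and volume forms by $x_1^s$ and $x_2^s$ thus gives a family of data on one flat fibration over $Z$, with fibre $N\times N$. The line bundle $L\boxtimes L$ is positive along this fibre, and its $1$-form is
\[
\vt_s(y_1,y_2)=x_1^{s*}\vt^L(y_1)+x_2^{s*}\vt^L(y_2).
\]
By \eqref{nd}, it has two properties.
\begin{enumerate}
\item[(A)] For $s=1$ we have $|\vt_s|>0$ near $Z^\sigma$, because $(x_1,x_2)$ is a fibrewise submersion there.
\item[(B)] On $Z^\sigma$ for all $s$, and on all of $Z$ for $s=0$, we have $|\vt_s|>0$ when $y_1=y_2$. Indeed the restriction of $\vt_s$ to $TX$ is then $2\vt^L$.
\end{enumerate}

In this section put $F_p=F(L^p\otimes\eta)$. For a flat bundle $E$ on $M$, set
\[
\Theta_p(E)=\tfrac12\Theta\big(x^*(E\otimes F_p\otimes F_p)\big),
\]
computed with the data for $s=1$. Here $\sigma$ exchanges the two factors $F_p$ and acts trivially on $E$.

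By (A) and Lemma \ref{gap}, there is a gap near $Z^\sigma$. So, modulo $\equiv$, the form $\Theta_p(E)$ is independent of the metric on $E$, and it is additive in direct sums. By Proposition \ref{nil}, it vanishes on multiples of products of $\nu$ virtual bundles of rank zero.

Let $\psi^2E=\mathrm{Sym}^2E-\Lambda^2E$ be the second Adams operation.

\begin{lemma}\label{first}
We have $\Theta_p^{[2j]}(\psi^2E)\equiv2^{j+1}\tau^{[2j]}(E\otimes F_p)$.
\end{lemma}
\begin{proof}
On $Z'$, the bundle $(E\otimes F_p)\boxtimes(E\otimes F_p)$ has a global gap by Lemma \ref{gap}. By Proposition \ref{trunc}(iv) and Lemma \ref{kun}, its form $\Theta^{[2j]}$ is $\equiv2^{j+2}\tau^{[2j]}(E\otimes F_p)$.

By Proposition \ref{trunc}(i), we may compute this form on $Z$. By (ii), we may then deform the metric on $E\otimes E$ to the one pulled back by $x$, keeping all other data fixed. Now $E\otimes E$ is the orthogonal sum of $\mathrm{Sym}^2E$ and $\Lambda^2E$, on which $\sigma$ acts by $1$ and $-1$. So the form is $\equiv2\Theta_p^{[2j]}(\psi^2E)$.
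\end{proof}

\subsection{The Koszul complex of the diagonal}\label{kos}
Put $W=H^0(N,L)$ and $V=\Lambda^2W$, and let $\sigma$ act on $V$ by $-1$. As $L$ is very ample, the sections $w\boxtimes w'-w'\boxtimes w$ of $L\boxtimes L$ generate the ideal of the diagonal. They define an equivariant Koszul complex $(\mathcal K,\phi)$ on $N\times N$, with
\[
\mathcal K^{-i}=\Lambda^iV\otimes(L\boxtimes L)^{-i}.
\]
The endomorphism $[\phi,\phi^*]$ is a nonnegative function that vanishes exactly on the diagonal.

Define $\mathcal X$ by the exact sequence on the diagonal
\begin{equation}\label{exc}
0\to\mathcal X\to V\otimes L^{-2}\to T^*N\to0.
\end{equation}
Locally, $\mathcal K$ is the Koszul complex of a regular sequence, tensored with an exterior algebra with zero differential. Its cohomology in degree $-i$ is therefore $\Lambda^i\mathcal X$, on which $\sigma$ acts by $(-1)^i$.

\begin{lemma}\label{second}
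For every flat bundle $E$ on $M$,
\[
\sum_i\Theta_{p-i}(E\otimes\Lambda^iV)\equiv\sum_i\tau\big(F(E\otimes\Lambda^i\mathcal X\otimes L^{2p}\otimes\eta^2)\big).
\]
\end{lemma}
\begin{proof}
Tensor $\mathcal K$ with $E\otimes(L^p\eta\boxtimes L^p\eta)$ and take global sections. This gives a flat complex $(\cE,v)$ on $Z$, with $\cE^{-i}=x^*(E\otimes\Lambda^iV\otimes F_{p-i}\otimes F_{p-i})$.

For $s=1$, the left side of the lemma is $\equiv\frac12\Theta(\cE)$. Indeed, the sign of $\sigma$ on $\Lambda^iV$ cancels the sign of the degree, and by Lemma \ref{heat}(a),(c) it does not matter whether we truncate at $1/p$ or at $1/(p-i)$.

We now apply Lemma \ref{gap} three times.
\begin{enumerate}
\item By (A), for $s=1$ all the operators $\cD_u$, $0\leq u\leq p$, have a gap near $Z^\sigma$. Hence $\Theta(\cE)\equiv\Theta(\cE,v)$ by Proposition \ref{trunc}(iii).
\item By (B) and compactness, $|\vt_s|^2+[\phi,\phi^*]$ is positive near $Z^\sigma$, uniformly in $s$. So $\cD_p$ keeps a gap there, and by (ii) we may move to $s=0$.
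\item For $s=0$, this function is positive everywhere. So $\Theta(\cE,v)\equiv\tau_\sigma(\cE,v)$ by (iv).
\end{enumerate}
By Serre's vanishing theorem, for large $p$ the cohomology of $(\cE,v)$ in degree $-i$ is $x^*F(E\otimes\Lambda^i\mathcal X\otimes L^{2p}\otimes\eta^2)$. These bundles are acyclic by Lemma \ref{gap}. Lemmas \ref{add} and \ref{kun} now show that $\tau_\sigma(\cE,v)$ is twice the right side of the lemma.
\end{proof}

\subsection{The proof of Theorem \ref{adams}}\label{concl}
Let $R$ be the representation ring of the algebraic group $\mathrm{GL}(W)$, tensored with $\mathbb Q$, and let $I_R$ be its augmentation ideal. By \S\,\ref{doub} and complete reducibility, $\Theta_p$ is defined on $R/I_R^\nu$ modulo $\equiv$.

The Chern character identifies $R/I_R^\nu$ with a quotient of the ring of symmetric power series, on which $\psi^2$ doubles the variables. So $\psi^2$ is surjective on $R/I_R^\nu$. Choose $U_i\in R$ with $\psi^2U_i=\Lambda^iV$ modulo $I_R^\nu$, and put $z=\sum_iU_iL^{-i}\in\overline K$.

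For $E\in R$, apply Lemma \ref{second} to $\psi^2E$, and Lemma \ref{first} to each $EU_i$. By Proposition \ref{lim} we get an equality of polynomials in $p$. At $p=0$ it reads
\begin{equation}\label{rel}
2^{j+1}\tau_\infty^{[2j]}(zE\eta)=\tau_\infty^{[2j]}\Big(\psi^2(E\eta)\sum_i\Lambda^i\mathcal X\Big).
\end{equation}
Here $\psi^2$ acts as a ring endomorphism of $\overline K$. By \eqref{exc},
\[
\psi^2z=\sum_i\Lambda^iV\cdot L^{-2i}=\Big(\sum_i\Lambda^i\mathcal X\Big)\prod_b(1+\alpha_b^{-1}).
\]

Let $\overline K_0\subset\overline K$ be the subring spanned by all the products $E\eta$, with $E\in R$ and $\eta$ a line bundle. By \eqref{rel}, for $y\in\overline K_0$,
\[
2^{j+1}\tau_\infty^{[2j]}(zy)=\tau_\infty^{[2j]}\Big(\psi^2(zy)\prod_b(1+\alpha_b^{-1})^{-1}\Big).
\]
By Lemma \ref{uni}, $z-2^{\dim V}$ is nilpotent, so $z$ is a unit of $\overline K_0$. Taking $y=z^{-1}\eta$ proves the theorem. \qed

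\section{The Riemann-Roch formula}

In \S\,\ref{bott} we recall the Bott forms. In \S\,\ref{lead} we use them to express the leading term of Bismut-Ma-Zhang, and in \S\,\ref{proofA} we prove Theorem \ref{A}.

\subsection{Bott forms}\label{bott}
Trivialize $\cN$ locally by its flat structure, and let $z_1,\dots,z_n$ be holomorphic coordinates on $N$. A \emph{Bott connection} on an equivariant bundle is a connection that extends $\bar\partial^N+d^M$. In a flat holomorphic frame, its connection form and its curvature lie in the ideal generated by the $dz_a$. So characteristic forms of degree greater than $n$ vanish.

Given a metric, let $\nabla^*$ be the adjoint of a Bott connection $\nabla$, and put $\nabla_r=(1-r)\nabla+r\nabla^*$. Let $Q$ be a real homogeneous polynomial of degree greater than $n$ in the Chern classes of several such bundles. On $\cN\times[0,1]$ write
\[
Q(dr\,\partial_r+\nabla_r)=Q(\nabla_r)+dr\wedge Q'_r,\qquad\text{and set}\quad\widetilde Q=-\pi i\int_0^1Q'_r\,dr.
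\]
The form $\widetilde Q$ is real. It is closed because $Q(\nabla)=Q(\nabla^*)=0$. Applying this over $M\times[0,1]$ shows that its class is independent of the Bott connections and the metrics.

For a line bundle $L$, write $\vt=\vt^L$ and take the Bott connection that is the Chern connection along $N$. Then $\nabla_r=\nabla-2r\vt$. With $c_r=c_1(\nabla_r)=c_0-\frac{ir}\pi d\vt$, we get, for $k\geq n$,
\begin{equation}\label{line}
\Big(\frac{c_1(L)^{k+1}}{(k+1)!}\Big)^{\!\sim}=-\int_0^1\vt\wedge\frac{c_r^k}{k!}\,dr.
\end{equation}

\begin{lemma}\label{gysin}
Let $\rho$ be as in \S\,\ref{flag}. Let $Q$ be a homogeneous polynomial of degree greater than $\dim N'$ in $c_1(\rho^*L)$ and the tautological first Chern classes. Let $\rho_*Q$ be the universal polynomial in the Chern classes of $L,\xi,TN$ that gives its Gysin image. Then $\rho_*\widetilde Q=(\rho_*Q)^\sim$ in cohomology.
\end{lemma}
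\begin{proof}
Connections on $\xi$ and $TN$ induce connections on the tautological line bundles by orthogonal projection. For unitary connections, the fibre integral of $Q$ equals $\rho_*Q$ as a form. This is because the Chern-Weil homomorphism commutes with equivariant integration over the flag manifold \cite[\S\,7.6]{BGV}. Both sides are polynomial in the connections, so the identity holds for all connections. Orthogonal projection preserves Bott connections, adjoints and affine combinations. Now apply the identity to $dr\,\partial_r+\nabla_r$.
\end{proof}

\subsection{The leading term}\label{lead}
Let $\widehat e^i$ be a second copy of an orthonormal coframe $e^i$ of $TX$, and let $\int^{\widehat B}$ be the Berezin integral in these variables. Put $\hv=\sum\vt(e_i)\widehat e^i$ and
\[
\widehat R=-\tfrac14\sum\langle R^{TX}e_i,e_k\rangle\widehat e^i\widehat e^k,\qquad
\mathcal B_t=\widehat R+\sqrt t\,\nabla\hv+t|\vt|^2,
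\]
where $\nabla=\nabla^M+d^N$ is the pull-back of $\nabla^{TX}$ to $\cN$. Up to a constant depending only on $m$, which is fixed by our normalization, the angular form is \cite[Chapter 3]{BZ}
\begin{equation}\label{MQ}
\Psi^L=\mathrm{const}\int_0^\infty\frac{dt}{\sqrt t}\int^{\widehat B}\hv\,e^{-\mathcal B_t}.
\end{equation}

\begin{prop}\label{top}
Under \eqref{nd},
\[
\lim_{p\to\infty}p^{-n-j-1}\tau^{[2j]}\big(F(L^p)\big)
=\kappa_j\int_{\cN/S}(\Psi^L-q^*\beta)\wedge\Big(\frac{c_1(L)^{n+j+1}}{(n+j+1)!}\Big)^{\!\sim}.
\]
\end{prop}
\begin{proof}
\emph{Step 1: the formula of Bismut-Ma-Zhang.} Let $\omega_p=\omega^{F(L^p)}$, and let $\Sigma_t$ be the principal symbol of the Toeplitz operator
\[
\widehat R-\frac{\omega_p^2}{4p}+\frac t{4p^2}|\widehat\omega_p|^2+\frac t{4p}\widehat\omega_p^2-\frac{\sqrt t}{2p}\nabla^{\mathrm u}\widehat\omega_p.
\]
We use \cite[Theorem 9.32]{BMZ} in the form recorded in \cite[\S\,5.3]{Ma}. It states that $p^{-n-j-1}\cT^{[2j]}(F(L^p))$ converges in $C^\infty(S)$ to the part of degree $2j$ of
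\begin{equation}\label{bmz}
C_m(2\pi i)^{-j}\int_X\int_0^\infty\frac{dt}{\sqrt t}\int^{\widehat B}\int_N\hv\wedge\vt\,e^{-\Sigma_t}\frac{c_1(L)^n}{n!},
\end{equation}
where $C_m$ depends only on $m$.

At a given point, choose coordinates in which $c_1(L)=\frac i{2\pi}\sum dz_a\wedge d\bar z_a$ along $N$. Denote derivatives in $z_a,\bar z_a$ by subscripts $a,\bar a$. The first correction in the product $T_fT_g$ has symbol $-p^{-1}\sum f_ag_{\bar a}$ \cite[Theorem 0.3]{MM}. By \eqref{der}, $\omega_p/2p$ has principal symbol $-\vt$, and $\nabla^{\mathrm u}T_g$ has principal symbol $d^Mg-\sum(\vt_ag_{\bar a}+\vt_{\bar a}g_a)$. Collecting terms,
\[
\Sigma_t=\widehat R+\sqrt t\,\nabla^M\hv+t|\vt|^2+\sum_a\mu_a\mu'_a,\qquad
\mu_a=\vt_a+\sqrt t\,\hv_a,\quad\mu'_a=\vt_{\bar a}-\sqrt t\,\hv_{\bar a}.
\]
The curvature of $\nabla_{1/2}$ is $-2\pi ic_{1/2}=\sum(dz_a\,d\bar z_a+dz_a\,\vt_a-d\bar z_a\,\vt_{\bar a})$. Therefore
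\begin{equation}\label{square}
-2\pi ic_{1/2}+\mathcal B_t=\Sigma_t+\sum_a(dz_a+\mu'_a)(d\bar z_a+\mu_a).
\end{equation}
Hence the part of top degree along $N$ of $\exp(2\pi ic_{1/2}-\mathcal B_t)$ is $(2\pi i)^ne^{-\Sigma_t}c_1(L)^n/n!$. By \eqref{MQ} and \eqref{bmz},
\begin{equation}\label{half}
\lim p^{-n-j-1}\cT^{[2j]}(F(L^p))=-C'_m\int_{\cN/S}\Psi^L\wedge\vt\wedge\frac{c_{1/2}^{n+j}}{(n+j)!}.
\end{equation}
The same computation without the hatted terms gives
\begin{equation}\label{hlim}
\lim p^{-n-j-1}h^{[2j+1]}(F(L^p))=-\int_N\vt\wedge\frac{c_{1/2}^{n+j}}{(n+j)!}.
\end{equation}

To find $C'_m$, let $N$ be a point and $j=0$. For odd $m$, take $X=\mathbb S^1\times\mathbb S^{m-1}$ and $\vt=a\,d\theta/2\pi$ with $a>0$. Then $\cT=-2\log(2\sinh(pa/2))$, while the integral in \eqref{half} equals $a$. For even $m$, apply $d$ to \eqref{half} and use $d\cT=\int_Xe(TX)h$. This form is nonzero on a product of nonflat $2$-tori, for a suitable $g^L$ varying over $S$. In both cases $C'_m=1$.

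\emph{Step 2: a divisibility property.} Let $\cJ$ be the differential ideal generated by the $1$-forms on $S$. We claim that, for every $b\geq0$,
\begin{equation}\label{ideal}
\Psi^L\wedge\vt\wedge(d\vt)^b\in\cJ^b.
\end{equation}
Let $\mathsf e=\sum e^ie_i$ be the projection onto $TX$, and let $\mathsf T=\nabla\mathsf e$ be its torsion. The form $\mathsf T$ vanishes on two vertical vectors. Its mixed part is half the horizontal Lie derivative of $g^{TX}$, which is symmetric. So $\mathsf T\in\cJ$ and $\langle\mathsf T,\mathsf e\rangle\in\cJ^2$. Differentiating, we get $R^{TX}\mathsf e\in\cJ$ and $\langle R^{TX}\mathsf e,\mathsf e\rangle\in\cJ^2$.

Put $\lambda=\sum\vt(e_i)e^i$ and $\Omega=\sum(\nabla\hv)_i\wedge e^i$. Then $\vt-\lambda$ and $d\vt-\Omega$ lie in $\cJ$. The substitution $\widehat e^i\mapsto\widehat e^i+se^i$ preserves the Berezin integral. It sends $\widehat R$ to $\widehat R+sR_1+s^2R_2$, with $R_i\in\cJ^i$ by the previous paragraph. So
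\[
e^{s\sqrt t\,\Omega}\int^{\widehat B}\hv\,e^{-\mathcal B_t}=\int^{\widehat B}(\hv+s\lambda)\,e^{-\mathcal B_t-sR_1-s^2R_2}.
\]
Comparing the coefficients of $s^b$ and integrating in $t$, we get $\Omega^b\Psi^L\in\cJ^b+\lambda\cJ^{b-1}$. Since $\vt\wedge\lambda\in\cJ$, it follows that $\vt\,\Omega^b\Psi^L\in\cJ^b$. Expanding $d\vt=\Omega+(d\vt-\Omega)$ gives \eqref{ideal}.

\emph{Step 3: the dependence on $r$.} Consider the $2j$-form
\[
f(r)=\int_{\cN/S}(\Psi^L-q^*\beta)\wedge\vt\wedge c_r^{n+j}.
\]
It is a polynomial in $r$ of degree at most $2j$. For the term with $\Psi^L$, this follows from \eqref{ideal}. For the term with $\beta$, note that $\int_N\vt\wedge c_r^{n+j}$ has degree $2j+1$ on $M$, and that $\vt$ and each $d\vt$ contribute at least one to this degree.

By Bott's theorem, the $(n+1)$-st power of $c_r$ vanishes at $r=0$ and at $r=1$. So $f$ is divisible by $r^j(1-r)^j$, and therefore $f(r)=(4r(1-r))^jf(1/2)$. Since $\int_0^1(4r(1-r))^jdr=1/\kappa_j$, the proposition follows from \eqref{line}, \eqref{half} and \eqref{hlim}.
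\end{proof}

\subsection{The proof of Theorem \ref{A}}\label{proofA}
We work on the flag bundle $N'$, of dimension $n'$, with the system \eqref{sys}. By Lemma \ref{uni}, the assignment $x_i\mapsto\log L_i$ defines a ring homomorphism $\mathbb Q[[x_0,\dots,x_k]]\to\overline K(N')$. Composing it with the degree $2j$ part of $\tau'_\infty$, we get a functional $\mathsf t$ that vanishes on a power of the maximal ideal.

Let $y_1,\dots,y_{n'}$ be the linear forms corresponding to the quotients of the filtration of $TN'$. Modulo any power of the maximal ideal, the exponentials $e^{\bp\cdot x}$ span the ring. So Theorem \ref{adams} gives, for every power series $f$,
\begin{equation}\label{fe}
\mathsf t\Big(f(2x)\prod_b(1+e^{-y_b})^{-1}\Big)=2^{j+1}\mathsf t(f).
\end{equation}

Put $\Td(x)=\prod_by_b/(1-e^{-y_b})$ and $\ell(f)=\mathsf t(f/\Td)$. We have
\[
\Td(2x)\prod_b(1+e^{-y_b})=2^{n'}\Td(x).
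\]
Applying \eqref{fe} to $f/\Td$, we obtain $\ell(f(2x))=2^{n'+j+1}\ell(f)$. Thus $\ell$ vanishes on homogeneous polynomials of every degree other than $n'+j+1$, and
\begin{equation}\label{hom}
\tau_\infty'^{\,[2j]}(L_\bp)=\ell\big([\Td(x)\,e^{\bp\cdot x}]_{n'+j+1}\big)\qquad\text{for all }\bp\in\mathbb Z^{k+1}.
\end{equation}

It remains to identify $\ell$. Fix $\bp$ with positive entries, replace it with $a\bp$ in \eqref{hom}, and let $a\to\infty$. The leading coefficient is $\ell((\bp\cdot x)^{n'+j+1})/(n'+j+1)!$. By Proposition \ref{lim}, it is also given by Proposition \ref{top}, applied to $L_\bp$.

The sections $\vt_\bp|_{TX}$ and $\rho^*\vt^L|_{TX}$ are homotopic through nowhere vanishing sections, so their angular forms differ by an exact form. Moreover, the powers $(\bp\cdot x)^{n'+j+1}$ span the homogeneous polynomials of that degree. Hence, for every such polynomial $Q$, read with $x_i=c_1(L_i)$,
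\begin{equation}\label{ell}
\ell(Q)=\kappa_j\int_{\cN'/S}\rho^*(\Psi^L-q^*\beta)\wedge\widetilde Q.
\end{equation}

Now sum \eqref{hom} over the line bundle quotients of $\rho^*(L^p\otimes\xi)$. By Lemma \ref{push},
\[
\tau^{[2j]}_\infty(L^p\xi)=\ell(Q),\qquad Q=\big[\Td(TN')\,\ch(\rho^*(L^p\otimes\xi))\big]_{n'+j+1},
\]
where $Q$ is written in terms of Chern roots. The Todd class of the relative tangent bundle of a flag bundle has Gysin image $1$. So $\rho_*Q=[\Td(TN)\ch(L^p\otimes\xi)]_{n+j+1}$.

By \eqref{ell} and Lemma \ref{gysin}, we get $\tau^{[2j]}_\infty(L^p\xi)=P_j(p)$. Proposition \ref{lim} completes the proof. \qed

\section{The $L^2$-torsion forms}

In this section we prove Theorem \ref{B}. The point is that Proposition \ref{nil} holds without error on the universal cover $\widehat M$.

\subsection{Reduction to an exact vanishing}
We replace supertraces by $\Gamma$-supertraces. Acyclicity now means that the fibrewise operator on $\widehat M$ has a bounded inverse. The proofs of Lemmas \ref{add}, \ref{heat} and \ref{gap} apply without change, and the small time behavior is the same as on $M$. By Lemma \ref{heat}(b),(d), we have $\tau_{L^2}(F_p)\equiv\tau(F_p)$, which is also \cite[Theorem 0.2]{Ma}.

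\begin{prop}\label{exact}
Let $E_1,\dots,E_\nu$ be flat bundles on $M$, with $\nu>\dim M$, and let $\eta$ be an equivariant bundle. For large $p$,
\[
\tau_{L^2}\Big(F(L^p\otimes\eta)\otimes\prod_{i=1}^\nu(E_i-\rk E_i)\Big)=0.
\]
\end{prop}

Together with Lemma \ref{uni} and additivity, this shows that some difference of $p\mapsto\tau_{L^2}(F_p)$ vanishes for large $p$. So this function is eventually a polynomial. By Theorem \ref{A}, its part of degree $2j$ is $P_j$. Thus Proposition \ref{exact} implies Theorem \ref{B}.

\subsection{The proof of Proposition \ref{exact}}
Fix a large $p$ and put $F=F(L^p\otimes\eta)$. Use the bundles $E_J$ and the metrics from the proof of Proposition \ref{nil}, so that the terms containing $\beta$ cancel. Write $\mathrm{Str}$ for the alternating sum over $J$ of the $\Gamma$-supertraces. We must show that the corresponding alternating sum $\cT_0$ of $L^2$-torsion forms is exact.

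\emph{A family of superconnections.} On $S\times(0,\infty)$, let $A'$ be the de Rham superconnection of $E_J\otimes F$. Let $A''_s$ be the adjoint superconnection of $F$, for the metric scaled by $t^\sN$, coupled to the connection $\nabla^{E_J}+s\omega^{E_J}$. Its fibrewise part is $t\delta_s$, where $\delta_s$ has degree $-1$. For $s=1$, it is the adjoint of $A'$. For $s=0$, it involves only the flat connection of $E_J$, as in \cite{CM}. Put
\[
\mathbb A=dr\,\partial_r+ds\,\partial_s+(1-r)A'+rA''_s,\qquad\Phi=\varphi\,\mathrm{Str}\,e^{-\mathbb A^2},
\]
for $0<r\leq1/2$ and $0\leq s\leq1$. The form $\Phi$ is closed.

In the coordinates $(r,s,t')$, with $t'=rt$, the superconnection $\mathbb A$ extends smoothly to $r=0$. Its fibrewise part is conjugate to $\sqrt{(1-r)t'}\,(d+\delta_s)$.

The operator $d+\delta_s$ differs from the self-adjoint operator $\cD=d+\delta_1$ by an endomorphism bounded independently of $p$. So its wave group has finite propagation speed and grows at most exponentially. By the gap, for large $p$ we also have
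\[
\mathrm{Re}\,\langle(d+\delta_s)^2f,f\rangle\geq\tfrac12\|\cD f\|^2.
\]
Using these two facts in place of the spectral theorem, the proof of Lemma \ref{heat}(b),(d) still applies. Thus $\Phi$ decays exponentially as $t'\to\infty$. As $t'\to0$ it vanishes to infinite order, by the cancellation used in Proposition \ref{nil}.

\emph{Stokes' formula.} Integrate $\Phi$ over $t'$, and apply Stokes' formula on the rectangle of $(r,s)$. The contributions of the four sides add up to an exact form on $S$. We first examine three of them.

On $s=0$, the bundle $E_J$ enters only through its flat connection, which is trivial on $\widehat M$. All the $E_J$ have the same rank, so $\Phi=0$.

On $r=0$, we have $\mathbb A=(A'+ds\,\partial_s)+t'\delta_s$. The first term has total degree $1$ and square zero, and the second has degree $-1$. So $\mathbb A^2$ has no part of positive total degree, and $\Phi$ vanishes in positive degree.

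On $s=1$, we have $\mathbb A^2=2\,dr\wedge B-4r(1-r)B^2$. By the scaling used in Lemma \ref{kun}, this side contributes $\pm(2\pi i\kappa_j)^{-1}\cT_0^{[2j]}$ in degree $2j$. This form is purely imaginary.

It remains to show that the imaginary part of the contribution of $r=1/2$ is exact.

\emph{The side $r=1/2$.} Conjugate $\mathbb A$ by $t^{\sN/2}$, so that its fibrewise part becomes $\frac{\sqrt t}2(d+\delta_s)$. Let $c(e_i)$ and $\widehat c(e_i)$ denote $e^i\wedge-\,i_{e_i}$ and $e^i\wedge+\,i_{e_i}$. Then
\[
\cD=\sum c(e_i)\nabla^{\mathrm u}_{e_i}-\tfrac12\sum\widehat c(e_i)\,\omega^{E_J\otimes F}(e_i).
\]
For $w\geq0$, add the term $-\frac w2\sum\widehat c(e_i)\omega^F(e_i)$ to $d+\delta_s$. Since $c$ and $\widehat c$ anticommute, the estimates in the proof of Lemma \ref{gap} show that, for $s=1$, the new operator has square at least $c(1+w)^2p^2$. So the preceding bounds hold for all $w$, and we may apply Stokes' formula in the variables $(s,w)$.

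On $s=0$ we still have $\Phi=0$. On $s=1$ the superconnection is self-adjoint, so $\Phi$ is real. Hence the imaginary part of the integral of $\Phi$ over $(s,t)$ is independent of $w$, modulo exact forms.

Finally, apply Lemma \ref{heat} with $w$ as the large parameter. By (b) and the cancellation, the integral over $t\leq1/w$ is $O(e^{-cw})$. By (d), so is the integral over $t\geq1/w$. Let $w\to\infty$. Since exact forms constitute a closed subspace, the imaginary part is exact. Therefore $\cT_0$ is exact. \qed

\end{document}
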